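# Cohomology-free vector fields on manifolds that are not tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth vector field $X$ on a closed manifold is cohomology-free if every smooth function is the sum of a constant and a function $\mathcal L_Xu$ with $u$ smooth. Katok conjectured that, up to smooth conjugacy, the only examples are Diophantine constant vector fields on tori. This is known in dimension at most $3$. We show that it is false in every dimension $d\ge6$ by constructing a cohomology-free $C^\infty$ vector field on $\mathbb T^{d-3}\times S^3$. The Greenfield–Wallach conjecture and the analogous conjecture for diffeomorphisms are therefore false as well.

## 1. Introduction

### 1.1. Cohomological equations

Let $X$ be a smooth vector field on a closed, connected, orientable manifold. Deciding whether a time change of its flow is trivial, or whether the flow preserves a smooth volume, leads to the equation
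$$\mathcal L_Xu=\varphi-c,\tag{1.1}$$
where $\varphi$ is given and $c$ is a constant.

**Definition 1.1.** The field $X$ is *cohomology-free* if (1.1) has a solution $(u,c)\in C^\infty\times\mathbb R$ for every $\varphi\in C^\infty$. For a diffeomorphism $f$, one replaces $\mathcal L_Xu$ by $u\circ f-u$.

A vector $\omega\in\mathbb R^d$ is *Diophantine* if there are $c,C>0$ with $|m\cdot\omega|\ge c|m|^{-C}$ for all $m\in\mathbb Z^d\setminus\{0\}$. Fourier series show that the corresponding constant field on $\mathbb T^d$ is cohomology-free.

**Conjecture 1.2** (Katok, see [Hu]). Every cohomology-free vector field is smoothly conjugate to a Diophantine constant field on a torus.

### 1.2. Cohomology-free dynamical systems

Greenfield and Wallach [GW] had made the same conjecture for *globally hypoelliptic* fields, those for which a distribution $U$ is smooth whenever $\mathcal L_XU$ is. The two classes of fields coincide ([CC], [F, §3]). The version for diffeomorphisms is attributed to Herman and Katok (see [Ka]).

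Kocsard [Ko], Forni [F] and Matsumoto [Ma] proved Conjecture 1.2 in dimension $3$, using Taubes' proof of the Weinstein conjecture. In arbitrary dimension it holds on tori ([LS], [Ko]) and for homogeneous flows [FFR]. Every cohomology-free flow fibers over a Diophantine flow on the torus whose dimension is the first Betti number [RR]. It also embeds continuously in a linear flow on an abelian group [FP].

The works closest to ours concern skew products. Avila, Fayad and Kocsard [AFK] constructed diffeomorphisms of manifolds other than tori whose only invariant distributions are the multiples of the volume. This makes coboundaries dense among functions of mean zero, but it does not solve the cohomological equation. Karaliolios [Ka] showed that, for quasi-periodic skew products on homogeneous spaces of compact type, there are no cohomology-free examples in the almost reducible regime.

### 1.3. Main results and outline

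We identify $S^3$ with $\mathrm{SU}(2)$.

**Theorem A.** *For every $d\ge6$ there are a Diophantine vector $(\omega,\eta)\in\mathbb R^3\times\mathbb R^{d-6}$ and $C^\infty$ maps $A^\pm\colon\mathbb T^3\to\mathfrak{su}(2)$ such that the vector field*
$$\dot\theta=\omega,\qquad\dot\vartheta=\eta,\qquad\dot g=A^+(\theta)g-gA^-(\theta)\tag{1.2}$$
*on $\mathbb T^3\times\mathbb T^{d-6}\times\mathrm{SU}(2)$ is cohomology-free.*

**Corollary B.** *The conjectures of Katok and of Greenfield–Wallach fail in every dimension $d\ge6$. For every $d\ge5$, the manifold $\mathbb T^{d-3}\times S^3$ carries a cohomology-free diffeomorphism.*

The idea is as follows. We build a sequence of linear equations $\dot Y=a_nY$ over $\omega$, on ever slower time scales, each conjugate to the next up to a very small error. The map $a_n$ involves much lower frequencies than $a_{n+1}$. It generates the missing ones by sweeping a rotation speed through resonances. This allows a $C^\infty$ limit although consecutive scales are only polynomially related.

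Every second conjugacy also contains a factor that is exactly Haar distributed. The sweeps spoil this equidistribution, so we sweep on the left and on the right of $\mathrm{SU}(2)$ at disjoint times. At each moment one side is idle, and that side averages out every function on the fiber.

Successive conjugation goes back to Anosov and Katok [AK], and equidistributed loops are used to produce coboundaries in [AFK]. The passage between scales is in the spirit of the renormalization of cocycles [Kr]. The sweeps are modelled on Landau–Zener transitions. No result from these sources is needed below.

Section 2 contains three preliminary lemmas. In Section 3 we reduce Theorem A to two propositions and prove them. Section 4 lists what remains open.

### 1.4. Notation and conventions

We write $\mathbb T=\mathbb R/\mathbb Z$ and $e(s)=e^{2\pi is}$. Integer vectors carry the $\ell^1$ norm and matrices the operator norm. An element $m\in\mathbb Z^3$ is also regarded as a *character* $\mathbb T^3\to\mathbb T$. Its *speed* is $\nu(m)=m\cdot\omega$.

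A dot denotes the derivative along the linear flow. For an $\mathrm{SU}(2)$-valued map $B$ and an $\mathfrak{su}(2)$-valued map $a$, put
$$B*a=\dot BB^{-1}+BaB^{-1}.$$
This is a group action. If $\dot Y=aY$, then $BY$ solves the equation with coefficient $B*a$.

Fix a sufficiently large integer $D$ and put $L_n=2^{D^n}$. Constants implied by $O(\cdot)$ **in an exponent** are absolute; in particular they do not depend on $D$. Constants $C_j$ do not depend on $n$. A quantity depending on $n$ is *negligible* if it is $O(L_n^{-k})$ for every $k$, uniformly in the other variables and indices. Shifting $n$ by a bounded amount does not change this notion.

We use the standard inequality
$$\|f\|_{C^j}^2\le C_j\|f\|_{C^0}\|f\|_{C^{2j}}.\tag{1.3}$$
It shows that a negligible sequence of functions is negligible in every $C^j$ norm, provided each of its $C^j$ norms is bounded by some power of $L_n$.

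## 2. Preliminary results

### 2.1. A criterion for coboundaries

Fix $\varrho\in C_c^\infty(0,1)$ with integral $1$. For a flow $\Phi^t$ with generator $X$, put
$$\mathcal E_T\varphi=\int\varrho(s)\,\varphi\circ\Phi^{sT}\,ds.$$

**Lemma 2.1.** *Suppose that $\|\psi\circ\Phi^t\|_{C^j}\le C_j(1+|t|)^j\|\psi\|_{C^j}$ for all $j,t,\psi$. Let $T_i>1$ satisfy $2T_i\le T_{i+1}\le T_i^C$ for some $C$. If $\varphi$ is smooth and $\|\mathcal E_{T_i}\varphi\|_{C^0}=O(T_i^{-k})$ for every $k$, then $\varphi=\mathcal L_Xu$ with $u$ smooth.*

*Proof.* Write $\mathcal E_i=\mathcal E_{T_i}$ and
$$\mathcal S_i\psi=-\int\varrho(s)\int_0^{sT_i}\psi\circ\Phi^t\,dt\,ds.$$
These operators commute, and $\mathcal L_X\mathcal S_i=1-\mathcal E_i$. The norm of $\mathcal S_i$ on $C^j$ is $O(T_i^{j+1})$. By (1.3), $\mathcal E_i\varphi$ decays faster than any power of $T_i$ in every $C^j$ norm. Hence
$$u=\mathcal S_0\varphi+\sum_{i\ge0}(\mathcal S_{i+1}\mathcal E_i\varphi-\mathcal S_i\mathcal E_{i+1}\varphi)$$
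converges in $C^\infty$, and
$$\mathcal L_Xu=(1-\mathcal E_0)\varphi+\sum_i(\mathcal E_i-\mathcal E_{i+1})\varphi=\varphi.\qquad\square$$

### 2.2. An equidistributed map

**Lemma 2.2.** *There is a smooth map $\beta\colon\mathbb T^6\to\mathrm{SU}(2)$ that sends Lebesgue measure to Haar measure.*

*Proof.* It suffices to find a smooth $a\colon\mathbb T^4\to[0,\pi/2]$ with distribution $\sin(2a)\,da$. Then $(e(s_1)\cos a,\,e(s_2)\sin a)$, with $(s_1,s_2)\in\mathbb T^2$, is uniformly distributed on $S^3\subset\mathbb C^2$.

Start with $f(x)=\sum_{i=1}^4\cos2\pi x_i$. Apart from its minimum and maximum, its critical points have indices $1,2,3$ and lie at the levels $-2,0,2$ respectively. We add four more critical points.

Near a diagonal arc, choose coordinates $(y,s)\in\mathbb B^3\times(-3,-1)$ in which $f=s$. There replace $f$ by $s+k(s)\psi(y)$, with $\psi$ and $k$ chosen as follows.

- The function $\psi\ge0$ has compact support. Its only critical point in $\{\psi>0\}$ is a nondegenerate maximum $\psi(0)=1$.
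- The function $k\ge0$ has compact support. The sum $s+k(s)$ has exactly two critical points, both nondegenerate: a maximum of value $0$, followed by a minimum of value $-2$.

This creates exactly two critical points, one of index $4$ at level $0$ and one of index $3$ at level $-2$. The symmetric modification where originally $1<f<3$ creates a point of index $0$ at level $0$ and a point of index $1$ at level $2$. The indices present are now $\{1,3\}$ at each of the levels $\pm2$, and $\{0,2,4\}$ at level $0$.

Choose a smooth positive measure $\mu$ that equals a constant $c_Q>0$ times Lebesgue measure in a Morse chart at each critical point $Q$. Let $\chi\in C_c^\infty(-4,4)$ equal $1$ near $\{-2,0,2\}$. The amplitudes are constant in the Morse charts, so stationary phase gives, as $\lambda\to+\infty$,
$$\int\chi(f)e^{i\lambda f}d\mu=-\frac{\pi^2}{\lambda^2}\sum_{|f(Q)|<4}c_Q(-i)^{\operatorname{ind}Q}e^{i\lambda f(Q)}+O(\lambda^{-\infty}).$$
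By the list of indices, we can choose the $c_Q>0$ so that the sum over each level vanishes. Then $f_*\mu$ has a smooth density on $(-4,4)$. This density is positive because each of these levels contains a regular point. Near $\pm4$ it is a positive multiple of the distance to the endpoint.

Put $a=\pi(f+4)/16$. The ratio of $\sin2a$ to the density of $a_*\mu$ is smooth and positive on the closed interval $[0,\pi/2]$. Multiplying $\mu$ by this function of $a$ gives a smooth positive probability measure under which $a$ has the required distribution. By Moser's theorem [Mo], every such measure is the image of Lebesgue measure under a diffeomorphism of $\mathbb T^4$. Compose $a$ with that diffeomorphism. $\square$

### 2.3. The frequencies

Put
$$N_n=L_n,\quad P_n=L_{n+2},\quad M_n=L_{n+3},\quad \ell_n=\begin{cases}L_{n+7},&n\text{ even},\\L_{n+5},&n\text{ odd},\end{cases}\quad\bar\ell_n=\max_{i\le n}\ell_i.$$
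Starting from the standard basis, define bases $(x_n,y_n,w_n)$ of $\mathbb Z^3$ by
$$\tau_n=M_nw_n,\qquad x_{n+1}=w_n,\qquad y_{n+1}=x_n-\ell_n^2\tau_n,\qquad w_{n+1}=y_n-\ell_n\tau_n.\tag{2.1}$$
The $\ell_i$ are distinct terms of the sequence $(L_j)$. Hence the matrix of the basis of index $n+1$, and its inverse, have norm at most $\prod_{i\le n}\ell_i^3\le\bar\ell_n^{\,6}$.

Each basis consists of nonnegative combinations of the next one. The closed cones on which $x_n,y_n,w_n$ have nonnegative speeds are therefore nested, and we choose $\omega\ne0$ in their intersection. Put $\nu_n=\nu(x_n)$. If some $\nu_n$ vanished, (2.1) would make all later speeds vanish, forcing $\omega=0$. So $\nu_n>0$, and we normalize $\nu_0=1$.

From (2.1) we get $\nu(w_n)\le\nu_n$, then $\nu(y_n)\le\nu_n$, and then
$$\nu(\tau_n)=M_n\nu_{n+1},\qquad0\le\nu_n-\ell_n^2\nu(\tau_n)\le\nu_{n+1},\qquad0\le\nu(y_n)-\ell_n\nu(\tau_n)\le\nu_{n+1}.\tag{2.2}$$
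In particular $\bar\ell_n^{\,-6}\le\nu_{n+1}\le\ell_n^{-1}$.

**Lemma 2.3.** *There are vectors $d_n\in\{0,\dots,N_n-1\}^{d-6}$ such that $(\omega,\eta)$ is Diophantine for $\eta=\sum_nd_n\nu_n$.*

*Proof.* Given $m\in\mathbb Z^3\setminus\{0\}$, take the least even $n$ with $\ell_n\ge100|m|^2$. The coordinates of $m$ in the basis of index $n$ are at most $|m|\ell_n^{1/2}\le\ell_n/10$. By (2.2), $|\nu(m)|\ge\nu_{n+1}\ge\ell_n^{-6}$. Minimality of $n$ gives $\ell_n\le C|m|^{2D^2}$. Thus $\omega$ is Diophantine.

Choose all entries of the $d_n$ independently and uniformly. Conditioning on the other digits, a coordinate of $\eta$ lies in a given interval of length less than $\nu_n$ with probability at most $1/N_n$. Since $\nu_{n+1}\ge N_n^{-6D^7}$, there is $c>0$ such that
$$\operatorname{Prob}\big(|m\cdot\omega+k\cdot\eta|<\varepsilon\big)\le C\varepsilon^c\qquad(k\ne0).$$
The Borel–Cantelli lemma shows that almost every choice works. $\square$

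We need a few more characters. Put
$$\alpha_n=N_n^4\tau_n,\qquad\sigma_n=N_n\alpha_n,\qquad\Theta_n=(\tau_n;x_n,y_n,w_n,\alpha_n,\sigma_n)\colon\mathbb T^3\to\mathbb T^6.$$
All six components of $\Theta_n$ have speed at most $\nu_n$. For even $n$ and $1\le j\le12$, put
$$z_{n,j}=P_n^j\ell_{n+1}^2\tau_{n+1}=P_n^j(x_{n+1}-y_{n+2}).\tag{2.3}$$
For odd $n$, put $z_{n,j}=0$. Let $z_n^+$ consist of the first six of these characters and $z_n^-$ of the last six.

Each of $\tau_{n+1},\alpha_{n+1},\sigma_{n+1},z_{n,j}$ is an integer multiple of $w_{n+1}$, with multiplier at most $\ell_n^{1/4}$.

## 3. The construction

The proof of Theorem A rests on two propositions.

**Proposition 3.1.** *For each sign and all $n$ beyond some $n_0$, there are smooth maps $a_n^\pm\colon\mathbb T^3\to\mathfrak{su}(2)$ and $B_n^\pm\colon\mathbb T^3\to\mathrm{SU}(2)$ such that:*

1. *$a_n^\pm$ is the composition of $\Theta_n$ with a function on $\mathbb T^6$ whose $C^j$ norm is at most $C_j\nu_nN_n^{2j+1}$ for every $j$;*
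2. *$\|B_n^\pm\|_{C^j}\le C_j\bar\ell_n^{\,O(j)}$ for every $j$;*
3. *$B_n^\pm*a_{n+1}^\pm-a_n^\pm$ is negligible.*

Put $G_n^\pm=B_{n_0}^\pm\cdots B_{n-1}^\pm$. The factors are unitary, so Leibniz' rule gives
$$\|G_{n+1}^\pm\|_{C^j}\le C_j\bar\ell_n^{\,O(j)}.\tag{3.1}$$
Define changes of variables
$$\Psi_n(\theta,\vartheta,g)=\Big(\theta,\ \vartheta+\sum_{i\le n}d_ix_i(\theta),\ G_{n+1}^+(\theta)\,g\,G_{n+1}^-(\theta)^{-1}\Big).$$

**Proposition 3.2.** *The maps in Proposition 3.1 can be chosen with the following property. Let $\varphi$ be smooth, with $\int\varphi(\theta,\vartheta,g)\,dg\equiv0$. For even $n$, write*
$$\varphi\circ\Psi_n=\sum_{m\in\mathbb Z^3}\varphi_{n,m}(\vartheta,g)\,e(m\cdot\theta).\tag{3.2}$$
*Then the coefficients $\varphi_{n,m}$ with $|\nu(m)|\le L_{n+1}^3\nu_{n+1}$ are negligible.*

### 3.1. Proof of Theorem A and Corollary B

For each sign,
$$G_{n+1}*a_{n+1}-G_n*a_n=G_n(B_n*a_{n+1}-a_n)G_n^{-1}.$$
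By Proposition 3.1 and (1.3), this is negligible in every $C^j$ norm. Hence $G_n^\pm*a_n^\pm$ converges to a smooth map $A^\pm$. Moreover $(G_n^\pm)^{-1}*A^\pm-a_n^\pm$ is negligible in every $C^j$ norm.

Let $X$ be the field (1.2). Its flow acts on $g$ by $g\mapsto Y^+g(Y^-)^{-1}$, where $\partial_tY^\pm=A^\pm(\theta+t\omega)Y^\pm$ and $Y^\pm|_{t=0}=1$. The $Y^\pm$ are unitary, so variation of constants bounds their $j$-th derivatives in $\theta$ by $C_j(1+|t|)^j$. The growth hypothesis of Lemma 2.1 follows.

By Lemma 2.3, equation (1.1) is solvable for functions of $(\theta,\vartheta)$. We may therefore assume that $\int\varphi\,dg\equiv0$. By Lemma 2.1 it suffices to show that $\mathcal E_T\varphi$ is negligible for $T=1/\nu_{n+1}$ and $n$ even.

Put $q=L_{n+1}$. In the coordinates given by $\Psi_n$, an orbit has the form $(\theta+t\omega,p(t))$, with $p=(\vartheta,g)$. The variable $\vartheta$ moves with constant velocity $\sum_{i>n}d_i\nu_i=O(q/T)$. The variable $g$ obeys (1.2) with coefficients $a_{n+1}^\pm$, up to errors negligible in every $C^j$ norm. By Proposition 3.1(1), the $j$-th derivative of $s\mapsto p(sT)$ is at most $C_jq^{2j}$.

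The functions $\varphi_{n,m}$ are bounded in every $C^j$ norm, uniformly in $n$ and $m$. The contribution of the term $m$ in (3.2) to $\mathcal E_T\varphi$ is
$$e(m\cdot\theta)\int\varrho(s)\,\varphi_{n,m}(p(sT))\,e(sT\nu(m))\,ds.$$
If $T|\nu(m)|\le q^3$, this is negligible by Proposition 3.2. Otherwise, integrating by parts $j$ times bounds it by $C_jq^{-j}$, so it is again negligible.

The number of $m$ with $|m|\le\ell_n^D$ is bounded by a power of $L_n$. By (3.1), the sum of the remaining terms of (3.2) is negligible. This proves Theorem A.

Cohomology-free fields are globally hypoelliptic [F, §3], and $\mathbb T^{d-3}\times S^3$ is not a torus. This gives the first assertion of Corollary B.

For the second, let $f$ be the return map to $\Sigma=\{x_0=0\}\cong\mathbb T^{d-4}\times S^3$. The return time is $1$. Given $\psi\in C^\infty(\Sigma)$, define $\varphi(\Phi^sp)=\varrho(s)\psi(p)$ for $p\in\Sigma$ and $0\le s<1$. Solving (1.1) and integrating over one return gives $u\circ f-u=\psi-c$ on $\Sigma$. $\square$

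### 3.2. Proof of Proposition 3.1

Fix a sign and a large $n$. We omit the sign and the index $n$, and use a prime for the index $n+1$. Thus
$$x'=w,\qquad y'=x-\ell^2\tau,\qquad w'=y-\ell\tau,\qquad\tau'=M'w'.$$
Put $\nu_\tau=\nu(\tau)$ and $R=P^{13}\nu'$. Then $N^{10}R/\nu_\tau\to0$.

The *active arc* is $(0,\frac14)$ for the sign $+$ and $(\frac12,\frac34)$ for the sign $-$. Its complement in $\mathbb T$ is the *idle arc* $I$.

Given $a'$, we shall construct $a$ and $B$. A compactness argument then produces the whole sequence.

#### 3.2.1. Norms

Let $r=r_n$ be a nondecreasing sequence of positive integers tending to infinity. Put
$$S=\lceil N^{1/r^2}\rceil,\qquad K=96(2S+1)^{11}.$$
Finitely many quantities $C(r)$ appear below, each depending only on $r$ and on functions fixed once and for all. We let $r_n$ grow so slowly that all of them are $N^{o(1)}$. Then also $K^{O(r)}=N^{o(1)}$, while $N^{-r}$ is negligible.

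For matrix-valued functions on $\mathbb T^6$, with coordinates $(\tau;x,y,w,\alpha,\sigma)$, put
$$\|a\|_n=\sum_{l\in\mathbb Z,\ k\in\mathbb Z^5}|\hat a(l,k)|\,(1+|l|)^r(1+|k|)^{r^3}.$$

We also use an auxiliary torus $\mathbf T=\mathbb T^3\times\mathbb T\times\mathbb T^{11}$, with independent coordinates $(\tau,\alpha,y;u,v)$. The original $\mathbb T^3$ maps to $\mathbf T$ by the characters $\tau,\alpha,y$ and
$$u=\tau',\qquad v=(x',y',w',\alpha',\sigma',z),$$
where $z=z_n^\pm$ belongs to the chosen sign. Both $\mathbb T^6$ and $\mathbf T$ carry the linear flows induced by $\omega$. Functions on them are pulled back to $\mathbb T^3$ without change of notation.

Write frequencies on $\mathbf T$ as $\kappa=(l,l_1,l_2;j,k)$, and put
$$\|f\|=\sum_\kappa|\hat f(\kappa)|\,(1+|l+Kj|)^r(1+|k|)^{r^3}(1+|\kappa|/N^2)^r.$$
Both norms are submultiplicative. Let $\langle f\rangle$ denote the average of $f$ over $(\tau,\alpha,y)$.

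By (2.2) and (2.3), if $|\kappa|\le N^3$, then
$$|\nu(0;j,k)|\le R,\qquad\text{and}\qquad|\nu(\kappa)|\ge\nu_\tau/2\ \text{ if }(l,l_1,l_2)\ne0.\tag{3.3}$$

#### 3.2.2. Generating the new frequencies

**Lemma 3.3.** *There is a smooth map $E\colon\mathbb T^6\to\mathrm{SU}(2)$, equal to $1$ for $\tau\in I$, with the following property. To each $\mathfrak{su}(2)$-valued $f$ on $\mathbf T$ one can assign smooth $\mathfrak{su}(2)$-valued functions $c(f)$ on $\mathbb T^6$ and $\tilde c(f)$ on $\mathbf T$, depending linearly on finitely many Fourier coefficients of $f$, such that:*

1. *$E^{-1}cE=\tilde c$ on $\mathbb T^3$, and $\tilde c=0$ on $\{\tau\in I\}\subset\mathbf T$;*
2. *$\|\langle\tilde c\rangle-\langle f\rangle\|_{C^0}\le(10/N)^r\|f\|$;*
3. *$\|\dot EE^{-1}\|_n\le N^{o(1)}\nu$, $\ \|c\|_n\le N^2\|f\|$ and $\|\tilde c\|\le N^3\|f\|$.*

*Proof.* Choose a basis $H_1,H_2,H_3$ of $\mathfrak{su}(2)$ with $H_p^2=-1$ and $[H_p,H_{p+1}]=2H_{p+2}$, indices being taken modulo $3$. Put $Z_p=H_p+iH_{p+1}$. Then
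$$\exp(-\pi FH_{p+2})\,Z_p\exp(\pi FH_{p+2})=e(F)Z_p\qquad(F\in\mathbb R).\tag{3.4}$$
Below, $\operatorname{Re}$ denotes the real part in $\mathfrak{su}(2)\otimes\mathbb C$.

*Cutoffs.* For $b=1,2,3$, fix a smooth $\zeta_b\colon\mathbb R\to[0,1]$ equal to $1$ for $|t|\le b/8$ and to $0$ for $|t|\ge b/8+1/16$. Put $\rho(t)=t\zeta_3(t)$. When applied to an angle, these functions are extended periodically from $[-\frac12,\frac12]$. Fix also a smooth $\chi$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\chi(t+j)=1$.

Put
$$s=N\rho(\alpha)-\rho(\sigma).$$
On $\mathbb T^3$ we have $\sigma=N\alpha$. So wherever $\alpha,\sigma\in[-\frac38,\frac38]$, the number $s$ is the integer nearest to $N\alpha$.

*Slots.* To each pair $\iota=(p,k)$, with $p\in\{1,2,3\}$, $k\in\mathbb Z^{11}$ and $|k|\le S$, assign an open interval of length $8/K$ in the active arc. By the choice of $K$, these *slots* can be taken disjoint. Let $\tau_\iota$ be the center of the slot, regard $\tau$ as a real coordinate there, and put
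$$\xi=K(\tau-\tau_\iota)/8,\qquad\chi_\iota(\tau)=K\chi(8\xi).$$
The condition on $\chi$ gives
$$\int\chi_\iota(\tau)e(jK\tau)\,d\tau=\delta_{j0}\qquad(j\in\mathbb Z).\tag{3.5}$$

*Definition of $E$ and $c$.* On $\mathbb T^3$ we have $k\cdot v=k_1x'+k_2y'+\mu_kw'$ for an integer $\mu_k$ with $|\mu_k|\le S\ell^{1/4}$. Define the following functions on $\mathbb T^6$:
$$\mu=\mu_k+M's,\qquad\lambda=k_2\ell^2+\mu\ell+Ks,$$
$$F_\iota=\mu\,\zeta_2(\xi)\zeta_2(\alpha)\zeta_2(\sigma)\rho(y)-\lambda\,\tau\,\zeta_3(\xi).\tag{3.6}$$
Note that $|\mu|\le\ell^{1/2}$. The $F_\iota$ have disjoint supports. Put
$$E=\exp\Big(\pi\sum_\iota F_\iota H_{p+2}\Big).$$

Write $\langle f\rangle=\sum_pf_p(u,v)H_p$ with $f_p$ real. Let $c_0=(\int\zeta_1)^{-2}$, and put
$$c=c_0N\operatorname{Re}\sum_\iota\chi_\iota(\tau)\zeta_1(\alpha)\zeta_1(\sigma)\zeta_1(y)\,e(k_1w+k_2x)\sum_{|j|\le N/10}\hat f_p(j,k)e(jK\tau)\,Z_p.$$

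*Proof of (1).* Consider a point of $\mathbb T^3$ in the support of the term $\iota$. There all cutoffs in (3.6) equal $1$, and $s,\mu,\lambda$ are integers. Modulo $1$,
$$k_1w+k_2x+F_\iota=k_1w+k_2(x-\ell^2\tau)+\mu(y-\ell\tau)-Ks\tau=k\cdot v+s(u-K\tau).$$
For an integer $b$ and $|\alpha|\le\frac12$, let $\gamma_b(\alpha)=\zeta_1(\alpha)\zeta_1(N\alpha-b)$, where the second factor is not periodized. By (3.4), assertion (1) holds with
$$\tilde c=c_0N\operatorname{Re}\sum_\iota\chi_\iota(\tau)\zeta_1(y)\,e(k\cdot v)\sum_{|b|\le N}\gamma_b(\alpha)e\big(b(u-K\tau)\big)\sum_{|j|\le N/10}\hat f_p(j,k)e(jK\tau)\,Z_p.$$

*Proof of (2).* By (3.5), averaging in $\tau$ keeps only the terms with $b=j$. For $|j|\le N/10$ we have $\int\gamma_j=N^{-1}\int\zeta_1$. So $\langle\tilde c\rangle$ is exactly the truncation of $\langle f\rangle$ to $|j|\le N/10$, $|k|\le S$. Every omitted frequency has weight at least $(N/10)^r$.

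*Proof of (3).* In either norm, the functions $\chi_\iota$, $\zeta_2(\xi)$, $\tau\zeta_3(\xi)$ and their first derivatives in $\tau$ have size at most $C(r)K^{O(r)}=N^{o(1)}$. Fixed functions of the other coordinates have norm at most $C(r)$. There are at most $K$ slots.

The term $k_2\ell^2\tau\zeta_3(\xi)$ contributes at most $N^{o(1)}\ell^2\nu_\tau$ to $\|\dot F_\iota\|_n$. By (2.2), the other terms contribute at most $N^{O(1)}\ell^{3/2}\nu_\tau\le\nu$. This gives the first bound.

The second bound follows from the formula for $c$, since $\hat f_p(j,k)$ has weight at least $(1+K|j|)^r(1+|k|)^{r^3}$ in $\|f\|$.

For the third, $\gamma_b$ is a bump of width at most $1/N$, so $\|\gamma_b\|\le C(r)$. Also $\|e(b(u-K\tau))\|\le2^r$ for $|b|\le N$, because this frequency has $l+Kj=0$. Summing over $b$ gives $\|\tilde c\|\le N^{2+o(1)}\|f\|$. $\square$

#### 3.2.3. Stopping the motion on the idle arc

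Let $a'$ be smooth, with $\|a'\|_{n+1}\le N'\nu'$. Fix a smooth $\delta\colon\mathbb T\to\mathbb R$ with $\partial_\tau\delta=-1$ on $I$, and put $\Delta=\delta(\tau)/\nu_\tau$. Let $U(\theta)$ be the value at time $\Delta(\theta)$ of the solution of
$$\partial_tY=a'(\theta+t\omega)Y,\qquad Y(0)=1.$$
Thus $U$ is a function of $(\tau,\Theta')$. With $\beta$ from Lemma 2.2, put
$$V=\beta\big(z+\Delta\,\nu(z)\big)\,U.\tag{3.7}$$

**Lemma 3.4.** *There is an $\mathfrak{su}(2)$-valued function $b_*$ on $\mathbf T$, depending continuously on $a'$, such that $\|b_*\|\le R$, $b_*=0$ for $\tau\in I$, and $V*a'-b_*$ is negligible on $\mathbb T^3$.*

*Proof.* Put $b=\beta(z)*a'$, a function of $(u,v)$. If $\dot Y=a'Y$ along an orbit, then $VY$ at time $t$ equals $\beta(z)Y$ at time $t+\Delta$. Hence
$$(V*a')(\theta)=(1+\partial_\tau\delta)\,b(\theta+\Delta\omega).$$
Since $r_{n+1}\ge r$ and $N'\le P$,
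$$\sum_{j,k}|\hat b(j,k)|(1+|j|)^r(1+|k|)^{r^3}\le C(r)P^{12}\nu'.$$
Truncating $b$ to $|j|,|k|\le N$ therefore causes a negligible error. Put
$$b_*=(1+\partial_\tau\delta)\sum_{|j|,|k|\le N}\hat b(j,k)\,e(ju+k\cdot v)\,e\big(\delta(\tau)\nu(0;j,k)/\nu_\tau\big).$$
By (3.3), the last factor has norm at most $C(r)$. Thus $\|b_*\|\le C(r)K^rP^{12}\nu'\le R$. $\square$

#### 3.2.4. Averaging

**Lemma 3.5.** *There are $\mathfrak{su}(2)$-valued functions $f$ and $h$ on $\mathbf T$ with the following properties:*

1. *$f$ depends continuously on $b_*$, and $\|f\|\le2R$;*
2. *$h$ is a trigonometric polynomial of degree at most $N^3$, and $\|h\|=o(1)$;*
3. *$\exp(h)*b_*-\tilde c(f)$ is negligible on $\mathbf T$;*
4. *$h$ is negligible on $\{\tau\in I\}$.*

*Proof.* Fix a smooth $\psi(\tau)\ge0$ of integral $1$, supported in the interior of $I$. Given $f$, define $h_0$ by
$$\hat h_0(\kappa)=\frac{\widehat{(\tilde c(f)-f)}(\kappa)}{2\pi i\,\nu(\kappa)}\qquad\text{if }|\kappa|\le N^3\text{ and }(l,l_1,l_2)\ne0,$$
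with all other coefficients zero. Put $h=h_0-\langle\psi h_0\rangle$, so that $\langle\psi h\rangle=0$. Both $h_0$ and $h$ are linear in $f$. By Lemma 3.3 and (3.3),
$$\|\dot h_0\|\le2N^3\|f\|,\qquad\|h\|\le\frac{N^4}{\nu_\tau}\|f\|,\qquad\|\dot h-\dot h_0\|\le\frac{N^4R}{\nu_\tau}\|f\|.$$

For $\|f\|\le2R$, the function $\tilde c-f-\dot h_0$ is negligible. Indeed, it consists of $\langle\tilde c-f\rangle$ and of terms with $|\kappa|>N^3$, whose weights exceed $N^r$.

Consider the map
$$f\longmapsto\exp(h)*b_*-\dot h_0=b_*+(\dot h-\dot h_0)+\sum_{j\ge1}\operatorname{ad}_h^j\Big(\frac{\dot h}{(j+1)!}+\frac{b_*}{j!}\Big).$$
It sends $0$ to $b_*$. On the ball $\|f\|\le2R$ its Lipschitz constant is $O(N^8R/\nu_\tau)=o(1)$. It therefore has a unique fixed point there, depending continuously on $b_*$. This proves (1)–(3).

On $\{\tau\in I\}$ both $b_*$ and $\tilde c$ vanish. By (3), the derivative of $\exp(h)$ along the flow is negligible there. Since $h$ is small, so is $\dot h$.

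Expand $h$ in all variables except $\tau$. There are $N^{O(1)}$ coefficients $h_\kappa(\tau)$, indexed by $\kappa=(0,l_1,l_2;j,k)$. Put $\Omega=\nu(\kappa)/\nu_\tau$. As $1/\nu_\tau$ is bounded by a power of $L_n$, the function $\partial_\tau h_\kappa+2\pi i\Omega h_\kappa$ is negligible on $I$. Using a real coordinate on $I$, we get
$$h_\kappa(\tau)=Q_\kappa e(-\Omega\tau)+\text{negligible}$$
for a constant matrix $Q_\kappa$. There are two cases.

- If $(l_1,l_2)\ne0$, then $|\Omega|\ge N^4/2$, whereas $h_\kappa$ has degree at most $N^3$. So $\int\psi h_\kappa e(\Omega\tau)\,d\tau$ is negligible, and hence so is $Q_\kappa$.
- If $(l_1,l_2)=0$, then $\Omega=o(1)$ and $\int\psi h_\kappa\,d\tau=0$. Again $Q_\kappa$ is negligible.

This proves (4). $\square$

#### 3.2.5. End of the proof

Given $a'$, put
$$a=\dot EE^{-1}+c(f),\qquad B=E\exp(h)\,V.\tag{3.8}$$
By Lemmas 3.3–3.5, up to negligible errors on $\mathbb T^3$,
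$$B*a'=E*\big(\exp(h)*b_*\big)=E*\tilde c=a.$$

Let $\mathcal K_n$ be the closure of $\{\dot EE^{-1}+c(f):\|f\|\le2R\}$. It is a nonempty compact subset of a finite-dimensional space of smooth functions. By Lemma 3.3(3), its elements satisfy $\|a\|_n\le N\nu$. They also satisfy Proposition 3.1(1). Indeed, in the explicit formulas for $\dot F_\iota$ and $c$, the amplitudes are $O(N\nu)$ and each differentiation costs a factor $O(KN)=O(N^2)$.

Thus $a'\mapsto a$ is a continuous map $\mathcal K_{n+1}\to\mathcal K_n$ for all large $n$. An inverse limit of nonempty compact sets is nonempty. We obtain a sequence $(a_n)$, and maps $B_n$, satisfying (1) and (3).

It remains to bound the factors of $B$. After rescaling time, $U$ is the time-one solution of a unitary equation whose coefficient has $j$-th derivatives in $(\tau,\Theta')$ at most $C_jN'^{2j}$. Variation of constants gives the same bound for $U$. Consequently:

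> $(\ast)$ The maps $\exp(h)$, $U$ and $\beta(z+\Delta\nu(z))$, as functions on $\mathbf T$, have $j$-th derivatives at most $C_jN'^{O(j)}$. The map $U$ does not depend on the coordinates $z$.

By (3.6), $E$ has $j$-th derivatives at most $C_j\ell^{O(j)}$ on $\mathbb T^6$. All the characters involved have size $\bar\ell_n^{\,O(1)}$. This gives (2). $\square$

### 3.3. Proof of Proposition 3.2

We use the maps (3.8). Fix a large even $n$ and put $q=L_{n+1}$. The parameters were chosen so that
$$\begin{gathered}\bar\ell_{n-5}=q,\qquad N_i\le q\ \ (i\le n+1),\qquad P_i\le q\ \ (i<n),\\ \ell_i\ge q^D\ \ (n-4\le i\le n),\qquad P_n=q^D,\qquad M_n=P_n^D.\end{gathered}\tag{3.9}$$
We cut $\varphi\circ\Psi_n$ into pieces, list the frequencies of each piece, and show that none of them is slow.

#### 3.3.1. The frequencies of a piece

Say that a map on $\mathbb T^3$ is *controlled by* characters $m_1,\dots,m_b$ with *ranges* $R_1,\dots,R_b$ if it equals $F(m_1,\dots,m_b)$ for a function $F$ on $\mathbb T^b$ satisfying
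$$|\partial^\gamma F|\le C_\gamma\prod_j(q^{O(1)}R_j)^{\gamma_j}\qquad\text{for all }\gamma.$$
Here $b$ is bounded and each range is at most a power of $L_n$.

Truncating the Fourier series of $F$ to $|k_j|\le q^{O(1)}R_j$, with the exponent increased by one, causes a negligible error. A fixed smooth function of controlled maps is controlled by the union of their lists.

**Lemma 3.6.** *Let $n-4\le i\le n$, and restrict $\tau_i$ to an arc of length $N_i^{-6}$. This arc lies in the idle arc of at least one sign. For the other sign, $E_i$ agrees there with a map controlled by one of the following lists.*

- *(a) The character $\tau_i$, with range $\ell_i^2$.*
- *(b) The characters $\tau_i,y_i$, with range $\ell_i^{1/2}$, and $\lfloor\lambda/2\rfloor\tau_i$, with range $1$. Here $\lambda$ is as in (3.6), for a fixed slot and a fixed integer $s$ with $|s|\le N_i$.*

*Proof.* The two active arcs are at distance $\frac14$, which gives the first assertion.

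Suppose the arc misses the support of $\zeta_2(\xi)\zeta_2(\alpha)\zeta_2(\sigma)$ for every slot. Then only the last term of (3.6) remains. It is a function of $\tau_i$ of amplitude at most $q^{O(1)}\ell_i^2$, and each differentiation costs $q^{O(1)}$. So (a) holds.

Otherwise the arc lies in one slot, and $\xi,\alpha,\sigma$ stay in $[-\frac38,\frac38]$ on it. Hence $s,\mu,\lambda$ are constant integers. Write $\lambda=2\lambda_0+\varepsilon$ with $\varepsilon\in\{0,1\}$. Then $E_i$ agrees on the arc with
$$\exp(-2\pi\lambda_0\tau H_{p+2})\,\exp\Big(\pi\big[\mu\,\zeta_2(\xi)\zeta_2(\alpha)\zeta_2(\sigma)\rho(y)-\varepsilon\tau\zeta_3(\xi)\big]H_{p+2}\Big).$$
Since $|\mu|\le\ell_i^{1/2}$, this gives (b). $\square$

For each $i$ with $n-4\le i\le n$, take a smooth partition of unity in $\tau_i$, at scale $N_i^{-6}$, subordinate to such arcs. Multiplying these partitions splits $\varphi\circ\Psi_n$ into $q^{O(1)}$ pieces. Fix one piece, and fix $(\vartheta,g)$.

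One sign is idle at step $n$ on this piece. For that sign $E_n=1$, and by Lemma 3.5(4) we may replace $\exp(h_n)$ by $1$ with a negligible error. By (3.1), (3.9), $(\ast)$ and Lemma 3.6, the resulting function is controlled by:

- the *initial characters* $x_{n-4},y_{n-4},w_{n-4}$, with range $1$;
- for each $i$ with $n-4\le i\le n$, the *characters of step $i$*. These are
$$x_i,\ y_i,\ \tau_i,\ x_{i+1},\ y_{i+1},\ w_{i+1},\ \tau_{i+1},\ z_{i,1},\dots,z_{i,12},$$
with range $1$, together with list (a) or (b).

The characters $\alpha$ and $\sigma$ do not appear because they are multiples of the corresponding $\tau$ by at most $q^5$.

Regard all the listed characters as independent variables. The six variables $z_n^\pm$ of the idle sign enter only through the factor $\beta$ in (3.7), translated by a function of $\tau_n$. By Lemma 2.2 and the invariance of Haar measure under translations and inversion, integrating in these six variables produces the factor $\int\varphi\,dg=0$.

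Consequently, up to a negligible error, the piece is a trigonometric polynomial whose frequencies have the form
$$m=m_{n-5}+m_{n-4}+\dots+m_n.\tag{3.10}$$
Here $m_{n-5}$ is an integer combination of the initial characters. For $i\ge n-4$, $m_i$ is an integer combination of the characters of step $i$. Each coefficient is at most $q^{O(1)}$ times the corresponding range. Finally, **the six coefficients of the idle $z_n^\pm$ in $m_n$ are not all zero.**

#### 3.3.2. Absence of slow frequencies

Proposition 3.2 follows by summing over the pieces, once we prove the next lemma.

**Lemma 3.7.** *Every $m$ as in (3.10) satisfies $|\nu(m)|>q^3\nu_{n+1}$.*

*Proof.* Suppose not. Call an element of $\frac12\mathbb Z^3$ *$i$-small* if it is a combination of $x_i,y_i,w_i,\tau_i,y_{i+1}$ with coefficients in $\frac12\mathbb Z$ of size $q^{O(1)}$. Such an element has speed at most $q^{O(1)}\nu_i$ in absolute value. From (2.2) and the list of ranges we also have
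$$|\nu(m_i)|\le q^{O(1)}\nu_i\qquad(n-4\le i\le n).\tag{3.11}$$

Put $m^{(i)}=m_{n-5}+\dots+m_{i-1}$. We show by induction that $m^{(i)}$ is $i$-small for $n-4\le i\le n$. This is clear for $i=n-4$. There are only five steps, so all exponents remain absolute.

Assume that $m^{(i)}$ is $i$-small. We claim that
$$m^{(i+1)}=\phi+\phi_0+\sum_{j=1}^{12}c_jz_{i,j},\tag{3.12}$$
where $\phi_0$ is $(i+1)$-small, the $c_j\in\frac12\mathbb Z$ have size $q^{O(1)}$, and
$$\phi\in\tfrac12\mathbb Z\,\tau_i\qquad\text{or}\qquad|\nu(\phi)|\ge\tfrac14\ell_i\,\nu(\tau_i).\tag{3.13}$$

In case (a), substitute $x_i=y_{i+1}+\ell_i^2\tau_i$, $y_i=w_{i+1}+\ell_i\tau_i$ and $w_i=x_{i+1}$. This gives (3.12) with $\phi\in\frac12\mathbb Z\,\tau_i$.

In case (b), use instead
$$\lambda\tau_i=k_2x_i+\mu y_i+Ks\,\tau_i-k_2y_{i+1}-\mu w_{i+1}.$$
By the definition of $\mu$, the character $\mu w_{i+1}$ is a combination of $w_{i+1}$, $\tau_{i+1}$ and the $z_{i,j}$ of the active sign, with coefficients of size $q^{O(1)}$. So (3.12) holds with $\phi=ax_i+by_i+c\tau_i$, where $a,b,c\in\frac12\mathbb Z$ have size
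$$q^{O(1)}\ell_i^{1/2}=o(\ell_i).$$
If $(a,b)\ne0$, then (2.2) gives the second alternative in (3.13). This proves the claim. In both cases, the coefficients of the $z_{i,j}$ of the idle sign are the same as in $m_i$.

Suppose that $i<n$. By (2.3) and (3.9), the $z_{i,j}$ are $(i+1)$-small. Our assumption on $m$ and (3.11) give $|\nu(m^{(i+1)})|\le q^{O(1)}\nu_{i+1}$. Hence $|\nu(\phi)|\le q^{O(1)}\nu_{i+1}$. By (3.13),
$$\phi=c\tau_i=cM_ix_{i+1}\qquad\text{with}\qquad|c|M_i\le q^{O(1)}.$$
Thus $m^{(i+1)}$ is $(i+1)$-small, which completes the induction.

Now apply (3.12) with $i=n$, so that its left side is $m$. We get
$$|\nu(\phi)|\le q^{O(1)}P_n^{12}\nu_{n+1}<\tfrac12M_n\nu_{n+1}=\tfrac12\nu(\tau_n).$$
By (3.13), $\phi=0$. Since $\nu(x_{n+1}-y_{n+2})\ge\nu_{n+1}/2$, equations (2.3) and (3.12) give
$$\Big|\sum_{j=1}^{12}c_jP_n^j\Big|\le q^{O(1)}.$$
But the $c_j\in\frac12\mathbb Z$ are not all zero, and they have size $q^{O(1)}=o(P_n)$. The left side is therefore at least $P_n/2=q^D/2$. For $D$ large this is a contradiction. $\square$

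This completes the proofs of Proposition 3.2, Theorem A and Corollary B.

## 4. Final remarks and problems

### 4.1. Dimensions four and five

Conjecture 1.2 holds for $d\le3$ and fails for $d\ge6$. Our construction uses three base frequencies and a fiber with two commuting transitive actions of a nonabelian group. It does not decide the two remaining dimensions.

**Problem 4.1.** Does Conjecture 1.2 hold in dimensions $4$ and $5$?

The examples have first Betti number $d-3$. They leave open the question, raised in [Ko], of whether a cohomology-free field can exist on a manifold with vanishing first Betti number.

### 4.2. Analytic vector fields

Compactly supported cutoffs are used throughout Section 3, notably to separate the left and right motions.

**Problem 4.2.** Is there a real-analytic cohomology-free vector field on a manifold that is not a torus?
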